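\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}\def\PP{{\mathbb P}}\def\QQ{{\mathbb Q}}\def\ZZ{{\mathbb Z}}\def\LL{{\mathbb L}}
\def\Ocal{{\mathcal O}}\def\Qcal{{\mathcal Q}}\def\Xcal{{\mathcal X}}\def\Ycal{{\mathcal Y}}
\def\Wcal{{\mathcal W}}\def\Gcal{{\mathcal G}}\def\Ccal{{\mathcal C}}
\def\reg{{\rm reg}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Periods missed by smooth hypersurfaces]{Cyclic covers and the periods missed by smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J70, 14D07, 14J10}
\keywords{Period map, cyclic cover, Hodge locus}

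\begin{document}

\begin{abstract}
The periods of smooth cubic fourfolds, and those of the cyclic covers attached to smooth cubic threefolds, cubic surfaces and plane quartics, fill the complement of finitely many Hodge divisors. We show that the same is true, inside the closure of the period image, for plane curves of every degree $d\ge 4$, and that it remains true on every closed subvariety of their moduli space. For surfaces in $\PP^3$ of every degree $d\ge 5$ we prove that an exception can only come from a stable limit with Wahl singularities. The main step is to solve a divergence equation on the limit of the ambient projective space.
\end{abstract}

\maketitle

\section{Introduction}

A smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ comes with two Hodge structures: its own, and that of the $d$-fold cyclic cover $Y$ of $\PP^{n+1}$ branched along it. One would like to read off from these whether a degenerating family has a smooth hypersurface as its limit. In a few cases this is possible. Laza \cite{laza} and Looijenga \cite{loo4} proved that the periods of smooth cubic fourfolds are those which avoid an arithmetic arrangement. Looijenga \cite{fermat} showed how, by restriction to cyclic covers, this yields the corresponding theorems for cubic threefolds \cite{act2}, \cite{ls1} and cubic surfaces \cite{act1}. Kond\=o \cite{kondo} found the same picture for plane quartics. There the cover cannot be dispensed with, since a very general hyperelliptic Jacobian of genus three is a Hodge generic limit of Jacobians of quartics.

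In these examples the period map has open image in a locally symmetric variety, and the possible degenerations are known explicitly. In general the image has large codimension, but one can still ask whether the points of its closure that are missed form a union of Hodge loci. We prove that this is so for plane curves of every degree $d\ge4$. Since the argument of \cite{fermat} depends on restriction to special subvarieties, we prove it in a form that survives such restriction: \emph{in any family of smooth plane curves, however special, a degeneration with no smooth plane limit either gives the cyclic covers infinite monodromy or makes their Mumford--Tate group drop}. The existence of vanishing cycles does not suffice for this, as they might span a Hodge substructure throughout the family. For surfaces in $\PP^3$ of degree $d\ge5$ we prove the same, using both $X$ and $Y$, unless the stable limit is a singular normal surface all of whose singularities are of Wahl type. This covers in particular the smooth limits that are not surfaces in $\PP^3$, such as those of Horikawa \cite{horikawa} and Mori \cite{mori}.

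This falls short of an answer for all hypersurfaces. Wahl limits do occur \cite{rana} and we have not been able to treat them. In dimension $n\ge3$ we obtain only a restriction on the singularities of the limit.

The cyclic covers were studied in all degrees by Carlson and Toledo \cite{ct}. Following Hacking \cite{hacking} and DeVleming \cite{dev}, we regard a hypersurface as a log Calabi--Yau pair, and we take limits in the sense of \cite{abb}. The use of the norm of a holomorphic form, and of its restriction to the regular part of a limit, to control a period map appears in Looijenga--Swierstra \cite{ls2}. Park \cite{park} has recently determined where the period map of $X$ is regular on the GIT compactification. Our question is a different one, and concerns limits at points of indeterminacy as well.

Section 2 shows that if the Hodge structure of $Y$ fails to detect a degeneration, then a distinguished holomorphic form on $Y$ is cohomologous to one supported away from all the singularities. Section 3 turns this into a divergence equation, which forces the limit to be mildly singular. Curves and surfaces are then treated in Sections 4 and 5, where the main results are Theorems \ref{thm:curves} and \ref{thm:surfaces}. The consequence for the period map is Theorem \ref{thm:image}. For the singularities of pairs we use the terminology and standard results of \cite{km}.

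\section{The volume form of a cyclic cover}

We fix $n\ge1$ and $d>n+2$, and put $m:=n+1$ and $c:=(n+2)/d$, so that $0<c<1$. Let $X\subset\PP^m$ be smooth with equation $f=0$, and let $Y$ be given by $z^d=f$. We write $V(Y)$ for the primitive part of $H^m(Y;\QQ)$ and $\Omega$ for $\sum_i(-1)^ix_i\,dx_0\wedge\cdots\widehat{dx_i}\cdots\wedge dx_m$. The holomorphic $m$-forms on $Y$ are spanned by the forms $a\Omega/z^{n+2+k}$, with $a(x)$ homogeneous of degree $k\le d-n-3$. Different values of $k$ give different characters of $\mu_d$. So
\[
\omega:=\Omega/z^{n+2}=\Omega/f^c
\]
spans the $(m,0)$-part of an eigenspace $V(Y)_\chi$. We may regard $\omega$ as a form on $\PP^m-X$ with values in a rank one local system $\LL$. Since $\chi\ne1$, we have
\[
V(Y)_\chi=H^m_c(\PP^m-X;\LL)=H^m(\PP^m-X;\LL).
\]

\subsection*{Inert degenerations}
By a \emph{degeneration} we mean a family $(X_t)$ of smooth hypersurfaces of degree $d$ in $\PP^m$ over $B-\{0\}$, where $(B,0)$ is a smooth pointed complex algebraic curve with local coordinate $t$. We freely shrink $B$ and make finite base changes. The degeneration has \emph{good reduction} if, after such a change, it is isomorphic to a family of smooth hypersurfaces over $B$.

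\begin{definition}
A polarized variation of Hodge structure on $B-\{0\}$ is \emph{inert} if its monodromy at $0$ is finite and, once that monodromy is made trivial, every rational Hodge substructure of the limit remains a Hodge substructure in all nearby fibers.
\end{definition}

So a variation is inert if it has finite monodromy and the Mumford--Tate group of the limit is the generic one.

\subsection*{The Calabi--Yau limit}
The pairs $(\PP^m,cX_t)$ are klt and Calabi--Yau. By \cite[Theorem 1.1(3)]{abb} they extend, after base change, to a flat projective family $\pi:(\Qcal,c\Xcal)\to B$ with the following properties. If $(Q,cX)$ denotes the central fiber, then $(\Qcal,c\Xcal+Q)$ is log canonical, $K_{\Qcal/B}+c\Xcal\sim_\QQ0$, and $\Xcal$ is $\QQ$-Cartier and relatively ample. From now on $X$ denotes this limit divisor.

The vertical part of the divisor of the pluricanonical form $\omega^{\otimes d}$ is numerically trivial over $B$, and hence is a multiple of $Q$. After a base change we multiply $\omega$ by a power of $t$ so as to remove it. Then $\omega$ is a multivalued relative volume form with divisor $-c\Xcal$.

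\begin{lemma}\label{lemma:plt}
Suppose that $V(Y_t)$ has trivial monodromy. Then $(\Qcal,c\Xcal+Q)$ is plt, so that $Q$ is normal and $(Q,cX)$ is klt. The class of $\omega_t$ extends holomorphically to $t=0$ with a nonzero limit.
\end{lemma}
\begin{proof}
The square of the Hodge norm of $\omega_t$ is a constant times $\int_{\PP^m}|\omega_t|^2$. On a log resolution, let $s+1$ be the largest number of divisors of log discrepancy zero for $(\Qcal,c\Xcal+Q)$ that have a point in common. A computation in local coordinates shows that the integral is comparable to $(\log|t|^{-1})^s$, see \cite[\S8]{bj}. The Hodge bundle and its metric extend over $0$, and a holomorphic section of logarithmic growth is bounded. Hence $s=0$ and the limit of $\omega_t$ is nonzero. By the Koll\'ar--Shokurov connectedness theorem the union of the divisors of log discrepancy zero is connected. So there is only one.
\end{proof}

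We assume from now on that the monodromy is trivial. Let $H$ be the closure in $\Qcal$ of a hyperplane of the generic fiber. As $Q$ is a prime divisor, we have
\[
K_{\Qcal/B}\sim-(n+2)H,\qquad \Xcal\sim dH .
\]
In particular $H$ is $\QQ$-Cartier and relatively ample. For $y\in Q$, the \emph{local cover at $y$} is the index one cover $\tilde\Qcal$ of the germ $(\Qcal,y)$ with respect to $H$. It is cyclic, and \'etale where $\pi$ is smooth. Its central fiber $\tilde Q$ is normal, klt and Gorenstein, and the preimage $\tilde X$ of $X$ is a Cartier divisor.

\begin{lemma}\label{lemma:free}
If $\tilde Q$ is smooth, then the local cover is trivial, so that $Q$ is smooth at $y$.
\end{lemma}
\begin{proof}
The covering group acts on the smooth $B$-germ $\tilde\Qcal$. Its fixed locus is smooth over $B$ and therefore meets the nearby fibers. But there the action is free.
\end{proof}

\subsection*{The support of the volume form}
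Put $U:=Q_\reg-X$. The local system $\LL$ extends across $U$. Choose a compact set $C\subset U$ such that $H^m_C(U;\LL)\to H^m_c(U;\LL)$ is onto. Over a small disk $\Delta\subset B$, a neighborhood of $C$ in $\Qcal$ is differentiably a product. We denote by $\Ccal$ the resulting copy of $C\times\Delta$. It is closed in $\pi^{-1}\Delta$.

\begin{lemma}\label{lemma:support}
If $V(Y_t)$ is inert, then there are classes $\gamma_j\in H^m_C(U;\LL)$ and holomorphic functions $h_j$ on $\Delta$ such that $[\omega_t]=\sum_jh_j(t)\gamma_j$ for $t\ne0$.
\end{lemma}
\begin{proof}
Let $\Ycal$ be the normalization of $\Qcal$ in the family of covers. After a base change it is \'etale along $U$. Denote the preimage of $U$ by $\hat U$. The maps
\[
H^m_c(\hat U)\to H^m(\Ycal_0)\to H^m_{\lim}(Y_t)\to V_{\lim}
\]
are $\mu_d$-equivariant morphisms of mixed Hodge structures. So the image $I$ of their composite is a $\mu_d$-invariant Hodge substructure, and $V_{\lim}=I\oplus I^\perp$.

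Since $(Q,cX)$ is klt, $\omega|\hat U$ is square integrable. It therefore extends to a nonzero holomorphic $m$-form on a smooth compactification, and such a form is not exact on $\hat U$. Thus the limit of $[\omega_t]$ is not orthogonal to $I$. The $(m,0)$-part of the $\chi$-eigenspace is a line and so lies in $I_\CC$ or in $I_\CC^\perp$. It follows that it lies in $I_\CC$.

By hypothesis $I$ is a subvariation over $\Delta$. Its equivariant Hodge numbers are constant, and so $[\omega_t]\in I_\chi$ for all $t$. The coordinates of this class in a basis of $I_\chi$ are holomorphic at $0$ by Lemma \ref{lemma:plt}.
\end{proof}

\section{A divergence equation on the limit}

Lemma \ref{lemma:support} says that $\omega_t$ is exact outside $\Ccal$ for $t\ne0$. We show that local primitives can be chosen so as to have limits at $t=0$, even at the singular points. The obstruction is the torsion of a certain cohomology module.

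\subsection*{A vanishing theorem}
The following lemma is proved by the covering method of Esnault and Viehweg \cite{ev}. We use the theorem that for a proper log smooth morphism to $(B,0)$, the higher direct images of the sheaves of relative logarithmic forms are locally free (Steenbrink \cite{steenbrink}; in this generality \cite[\S7]{ikn}).

\begin{lemma}\label{lemma:vanishing}
Let $\pi:\Wcal\to B$ be flat and projective of relative dimension $r$, with $\Wcal$ smooth. Assume that the reduced central fiber has simple normal crossings, and let $\Omega^p$ be the sheaf of relative $p$-forms with logarithmic poles along it. Let $L$ be a line bundle, ample on the general fiber, with $L\sim_\QQ A+F$, where $A$ is relatively semiample and $F$ is supported on the central fiber with coefficients in $[0,1)$. Then near $0$, the sheaf $R^q\pi_*(\Omega^p\otimes L^{-1})$ is zero for $p+q<r$ and torsion free for $p+q=r$.
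\end{lemma}
\begin{proof}
This is clear for $r=0$, and we proceed by induction. Take $B$ affine, $l$ large and divisible, and $S\in|lA|$ general. Then $S$ is smooth and transversal to all strata of the central fiber. The normalized cyclic cover defined by $lL\sim S+lF$ is log smooth over $(B,0)$ near $0$. The direct image of its sheaf of relative logarithmic $p$-forms has $\Omega^p(\log S)\otimes L^{-1}$ as a direct summand. So $R^q\pi_*(\Omega^p(\log S)\otimes L^{-1})$ is locally free.

Now tensor the residue sequence
\[
0\to\Omega^p\to\Omega^p(\log S)\to\Omega_S^{p-1}\to0
\]
with $L^{-1}$. For $p+q\le r$ we have $R^{q-1}\pi_*(\Omega^{p-1}_S\otimes L^{-1})=0$ by induction. So $R^q\pi_*(\Omega^p\otimes L^{-1})$ embeds in a locally free sheaf. For $p+q<r$ it has rank zero by the Akizuki--Nakano theorem.
\end{proof}

\subsection*{A complex of polyvector fields}
Let $\rho:\Qcal'\to\Qcal$ be a projective log resolution of $(\Qcal,Q)$ which is an isomorphism where $\pi$ is smooth. Its reduced central fiber is $Q'+\sum E_i$, with $Q'$ the strict transform of $Q$. Define rational numbers $a_i>0$ and $b_i\ge0$ by
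\[
K_{\Qcal'}+Q'+\sum E_i=\rho^*(K_\Qcal+Q)+\sum a_iE_i,\qquad \rho^*\Xcal=\Xcal'+\sum b_iE_i,
\]
where $\Xcal'$ is the strict transform of $\Xcal$. Let $\Omega^p$ be as in Lemma \ref{lemma:vanishing} and let $\Theta$ be the dual of $\Omega^1$. For $0\le k\le m$ we put
\[
D_k:=-k\Xcal'+\sum_i\lfloor a_i-kb_i\rfloor E_i,\qquad \Gcal^{-k}:=({\textstyle\bigwedge^k}\Theta)(D_k).
\]
The divergence $\delta$ is defined by $\iota_{\delta\theta}\omega=d(\iota_\theta\omega)$. Locally $\omega$ is a generator of $\Omega^m$ times rational powers of the equations of $\Xcal'$ and the $E_i$. So $\delta$ does not lower the order along $E_i$, and lowers the order along $\Xcal'$ by at most one. It therefore makes $\Gcal^\bullet$ a complex, which we consider in the analytic topology.

Where $\pi$ is smooth and away from $\Xcal$, the map $\theta\mapsto\iota_\theta\omega$ identifies $\Gcal^\bullet$ with the relative De Rham complex of $\LL$, shifted by $m$. At a point of $X_t$ with $t\ne0$, the complex is acyclic. For if $u$ is a coordinate that defines $\Xcal$ there, then $\Gcal^{-k}$ corresponds to $u^{k-c}\Omega^{m-k}$. Contraction with $u\partial/\partial u$ is then a null homotopy for the Lie derivative, which is invertible because $c\notin\ZZ$. So away from $0$, the hyperdirect image $R^0(\pi\rho)_*\Gcal^\bullet$ is the bundle with fibers $V(Y_t)_\chi$, and the section $1$ of $\Gcal^0$ represents $[\omega_t]$.

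\begin{lemma}\label{lemma:primitive}
If $V(Y_t)$ is inert, then $(\pi\rho)^{-1}\Delta-\Ccal$ has an open covering $(N_\lambda)$ with sections $\xi_\lambda\in\Gcal^{-1}(N_\lambda)$ and $\theta_{\lambda\mu}\in\Gcal^{-2}(N_\lambda\cap N_\mu)$ such that
\[
\delta\xi_\lambda=1,\qquad \xi_\lambda-\xi_\mu=\delta\theta_{\lambda\mu}.
\]
\end{lemma}
\begin{proof}
We have $\Gcal^{-k}=\Omega^{m-k}\otimes L_k^{-1}$, where
\[
L_k:=\Omega^m(-D_k)\sim_\QQ(k-c)\rho^*\Xcal+\sum_i\{a_i-kb_i\}E_i
\]
and braces denote the fractional part. Lemma \ref{lemma:vanishing} applies for $k\ge1$. Thus $R^q(\pi\rho)_*\Gcal^{-k}$ is zero for $q<k$ and torsion free for $q=k$. For $k=0$ this is obvious. The hypercohomology spectral sequence therefore has no terms of total degree $-1$, and its limit terms of total degree $0$ are submodules of torsion free modules. Hence $R^0(\pi\rho)_*\Gcal^\bullet$ is torsion free.

The sum $\sum h_j\gamma_j$ of Lemma \ref{lemma:support} defines a hypercohomology class of $\Gcal^\bullet$ with support in $\Ccal$. Its image in $R^0(\pi\rho)_*\Gcal^\bullet$ agrees with the class of $1$ away from $0$, and hence everywhere. As $\Delta$ is Stein, the two classes agree on $(\pi\rho)^{-1}\Delta$. So the class of $1$ vanishes on the complement of $\Ccal$. Writing it there as a \v Cech coboundary gives the assertion.
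\end{proof}

\subsection*{The singularities of the limit}
We need one fact about links.

\begin{lemma}\label{lemma:link}
Let $N$ be a klt germ of dimension $m\le3$ and let $Z\subset N$ be closed of codimension at least two. Let $R\to N$ be a resolution, isomorphic over $N-Z$, such that the preimage $E$ of $Z$ is a simple normal crossing divisor. Let $Z'\subset Z$ be an irreducible closed subset whose reduced preimage $E'$ is a divisor. Then the direct image of $\Omega_R^{m-1}(\log E)|_{E'}$ vanishes at a general point $y$ of $Z'$.
\end{lemma}
\begin{proof}
Suppose first that $Z'=\{y\}$, and take for $N$ a small conical neighborhood of $y$. The complex $\Omega_R^\bullet(\log E)|_{E'}$ computes $H^\bullet(N-Z)$ with its Hodge filtration. In particular the space of sections of its term of degree $p$ is $F^pH^p(N-Z)$.

For $m=2$ the link is a rational homology sphere, so this space is zero for $p=1,2$. For $m=3$, the space $N-\{y\}$ has only quotient singularities. Hence $H^2(N-Z)=H^2(N-\{y\})$ is the second local intersection cohomology group at $y$. By the decomposition theorem, the morphism of mixed Hodge structures $H^2(E')=H^2(R)\to H^2(N-Z)$ is onto (compare \cite{ds}). As the singularities are rational, $H^2(R,\Ocal_R)=0$, so that $H^2(R)$ is spanned by Chern classes of line bundles. Hence $F^2H^2(N-Z)=0$.

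If $Z'$ is a curve, then near a general point $(R,E)$ is a family of log resolutions of klt surface germs. The sheaf in question is an extension of the relative logarithmic $2$-forms by the relative logarithmic $1$-forms, both restricted to $E$. We have just seen that neither has a nonzero section on a fiber.
\end{proof}

\begin{proposition}\label{prop:limit}
Suppose that $V(Y_t)$ is inert. Then the scheme $X$ is smooth wherever $Q$ is smooth, and the pair $(Q,X)$ is log canonical. If $n\le2$, then $(Q,X)$ is plt.
\end{proposition}
\begin{proof}
The complex $\Gcal^\bullet$ restricts to $Q'$. Since $Q'$ has multiplicity one in the central fiber, $\Omega^p|Q'$ is the sheaf of $p$-forms on $Q'$ with logarithmic poles along $Q'\cap\bigcup E_i$. We restrict the sections of Lemma \ref{lemma:primitive} to $Q'$.

Fix $y\in X$, and note that $y\notin C$. On the local cover $\tilde Q$, write $\omega=\sigma/g^c$, with $g$ an equation of $\tilde X$ and $\sigma$ a generator of the canonical sheaf. Put
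\[
\beta_\lambda:=g^{-1}\iota_{\xi_\lambda}\sigma,\qquad\alpha_{\lambda\mu}:=g^{-2}\iota_{\theta_{\lambda\mu}}\sigma .
\]
The equations of Lemma \ref{lemma:primitive} become
\begin{align}
\sigma&=g\,d\beta_\lambda+(1-c)\,dg\wedge\beta_\lambda,\label{eq:one}\\
\beta_\lambda-\beta_\mu&=g\,d\alpha_{\lambda\mu}+(2-c)\,dg\wedge\alpha_{\lambda\mu}.\label{eq:two}
\end{align}
If $Q$ is smooth at $y$, then $\beta_\lambda$ is holomorphic there, and \eqref{eq:one} shows that $dg(y)\ne0$. This proves the first assertion.

In general, let $Z\subset\tilde Q$ be the preimage of the singular locus of $Q$. Choose a log resolution $R\to\tilde Q$ of $(\tilde Q,\tilde X)$ that maps to $Q'$ and is an isomorphism off $Z$, and for which the preimage $E$ of $Z$ is a divisor. Along $E_i$, the form $\sigma/g^k$ has order $a_i-kb_i$ as a logarithmic form. So by the definition of $D_k$, the forms $\beta_\lambda$ and $\alpha_{\lambda\mu}$ are logarithmic forms on $Q'$ multiplied by bounded multivalued functions. They are single valued on $R-E$, and hence are sections of $\Omega_R^\bullet(\log E)$. By \eqref{eq:one}, the form $\sigma/g$ then has at most logarithmic poles. This means that $(\tilde Q,\tilde X)$, and hence $(Q,X)$ near $y$, is log canonical.

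Now assume $m\le3$. We must show that $\sigma/g$ has no pole along a component $E_0$ of $E$. Since $\tilde Q$ is klt, this is clear unless the image $Z'$ of $E_0$ lies in $\tilde X$. In that case we may assume, after further blowing up, that the preimage $E'$ of $Z'$ is a divisor. Both $g$ and the logarithmic form $dg$ vanish on $E'$. By \eqref{eq:two}, the $\beta_\lambda$ therefore glue to a section of $\Omega^{m-1}_R(\log E)|_{E'}$. Lemma \ref{lemma:link} shows that this section is zero over a general point of $Z'$. So $\beta_\lambda$ vanishes along $E_0$ as a logarithmic form. The same then holds for
\[
\sigma/g=d\beta_\lambda+(1-c)\,d\log g\wedge\beta_\lambda .\qedhere
\]
\end{proof}

\begin{remark}
Only the listed properties of $(\Qcal,\Xcal)$ were used. If $X_t$ tends to a singular hypersurface of log canonical threshold greater than $c$, then we may take $\Qcal=\PP^m\times B$. Such a degeneration is therefore never inert, in any dimension and whatever the dimension of its singular locus.
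\end{remark}

\section{Plane curves}

We now take $n=1$. The singular points of $Q$ are dealt with by means of a standard property of the Brieskorn module.

\begin{lemma}\label{lemma:duval}
In a one-parameter smoothing of a Du Val singularity, a generator of the relative dualizing sheaf is not exact on the Milnor fiber.
\end{lemma}
\begin{proof}
Consider the relative dualizing sheaf modulo the differentials of relative K\"ahler $1$-forms. Over the base of the semi-universal deformation, this is a free module whose fiber at a point off the discriminant is $H^2$ of the Milnor fiber (\cite{greuel}, \cite[Chapter 8]{icis}). The same is then true after pulling back to the given smoothing. On the singular fiber, the differential of a K\"ahler form is a generator of the dualizing sheaf times an element of the Jacobian ideal. So the class of a generator is nonzero at $t=0$, and hence also for small $t$.
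\end{proof}

\begin{theorem}\label{thm:curves}
Let $(X_t)$ be a degeneration of smooth plane curves of degree $d\ge4$, with $d$-fold cyclic covers $Y_t$. If $V(Y_t)$ is inert, then the degeneration has good reduction.
\end{theorem}
\begin{proof}
We show that $Q$ is smooth at each point $y$. By Lemma \ref{lemma:free} it suffices to prove this for $\tilde Q$.

If $y\in X$, then $(\tilde Q,\tilde X)$ is plt by Proposition \ref{prop:limit}. So $\tilde X$ is a normal curve. As it is a Cartier divisor, $\tilde Q$ is smooth.

Suppose that $y\notin X$ and that $\tilde Q$ is singular. Then $\tilde\Qcal$ is a smoothing of a Du Val singularity, and a branch of $\omega$ generates its relative dualizing sheaf. Since $y\notin C$, the image of the Milnor fiber in $\PP^2-X_t$ avoids $\Ccal$. By Lemma \ref{lemma:support}, the form $\omega_t$ is exact on the Milnor fiber. This contradicts Lemma \ref{lemma:duval}.

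So $Q$ is a smooth del Pezzo surface of degree $9$, that is, a projective plane. Then $\Qcal\cong\PP^2\times B$ near $0$, and $X$ is smooth by Proposition \ref{prop:limit}.
\end{proof}

\section{Surfaces in projective three-space}

We next take $n=2$. The singularities of $\tilde Q$ are no longer necessarily of hypersurface type, and we have no substitute for Lemma \ref{lemma:duval}. We argue globally instead: a nontrivial limit of $\PP^3$ carries a divisor whose class cannot survive on a smooth surface in $\PP^3$.

\subsection*{Divisor classes of small degree}
We use Max Noether's theorem, in the form proved by Hartshorne \cite[Theorem 2.1]{hartshorne}. On a smooth plane curve of degree $d$, a line bundle of degree $kd-e$, with $0\le k\le d-3$ and $0\le e<d$, has at most $\binom{k+2}2-\min(e,k+1)$ independent sections.

\begin{lemma}\label{lemma:classes}
Let $S\subset\PP^3$ be a smooth surface of degree $d\ge5$ with hyperplane class $h$, let $L$ be a nontrivial line bundle on $S$, and put $e:=L\cdot h$. If $e=0$, then $L^2\le-4$. If $0<e\le d-2$, then $L^2\le e(e+1-d)<0$.
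\end{lemma}
\begin{proof}
Let $\Gamma$ be a general plane section. Riemann--Roch and repeated restriction to $\Gamma$ give
\begin{multline*}
1+p_g+\tfrac12\big(L^2-(d-4)e\big)\le h^0(L)+h^0(K_S-L)\\
\le h^0(\Gamma,L)+\sum_{k=0}^{d-4}h^0(\Gamma,kh-L),
\end{multline*}
where $p_g=\sum_{k=0}^{d-4}\binom{k+2}2$. If $0<e\le d-2$, then Noether's theorem bounds the right hand side by
\[
1+p_g-\sum_{k=0}^{d-4}\min(e,k+1)=1+p_g-e(d-3)+\tbinom e2 ,
\]
and the asserted inequality follows.

If $e=0$, then $L|\Gamma$ is nontrivial. For otherwise, on the blowup of $S$ along the axis of a Lefschetz pencil, all of whose members are irreducible, $L$ would be a multiple of a fiber. Intersecting with an exceptional curve shows that this multiple would be zero. So the right hand side is at most $p_g-1$, and $L^2\le-4$.
\end{proof}

\subsection*{Limits of translations}
Call a nonzero effective Weil divisor \emph{mobile} if it belongs to an irreducible algebraic family without fixed component. Let $\mathcal A:=\bigoplus_kH^0(\Qcal,\Ocal(kH))$, taken over the local ring of $(B,0)$. This algebra is finitely generated, and its generic fiber is a polynomial ring in four variables. Its reduction $A:=\mathcal A/t\mathcal A$ is a domain with $\operatorname{Proj}A=Q$. A basis $x_0,\dots,x_3$ of $A_1$ defines a rational map $\phi:Q\dashrightarrow\PP^3$.

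\begin{lemma}\label{lemma:mobile}
Either $\phi$ is an open embedding on $Q_\reg$, or $Q$ contains a mobile divisor $W$ with $H^2\cdot W\le\frac23$.
\end{lemma}
\begin{proof}
Let $\nu:\hat Q\to Q$ be a resolution on which $\phi$ becomes a morphism. Let $M$ be the pullback of the hyperplane class of $\PP^3$, and write $H$ also for $\nu^*H$. Both classes are nef and $H-M$ is effective. Therefore
\begin{equation}\label{eq:degrees}
1=H^3\ge H^2M\ge HM^2\ge M^3 .
\end{equation}

If $\phi$ is dominant, then it is birational by \eqref{eq:degrees}. The form $\Omega$ in the $x_i$ is then a nonzero section of the trivial bundle $K+4H$ on $Q_\reg$, and so vanishes nowhere. Hence $\phi$ is defined and \'etale on $Q_\reg$, and is an open embedding there.

If the image of $\phi$ is a curve, then that curve spans $\PP^3$ and has degree at least $3$. A component $W$ of a general fiber then has $H^2\cdot W\le\frac13$.

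There remains the case where the image is a surface $\Sigma$, of degree $a\ge2$. We first show that $a\le3$. Among the derivations with constant coefficients of the generic fiber of $\mathcal A$, those that preserve $\mathcal A$ form a lattice of rank $4$. This lattice reduces to a $4$-dimensional space of derivations of $A$ of degree $-1$. Its pairing with $A_1$ is degenerate, for otherwise the $x_i$ would be algebraically independent. So there is such a derivation $D\ne0$ that kills $A_1$. Then $x_0D$ is locally nilpotent of degree zero. It defines a nontrivial action of the additive group on $Q$, with orbits in the fibers of $\phi$.

We may choose $\hat Q$ so that the rational quotient by this action is a morphism on $\hat Q$ and $\nu$ is an isomorphism over an invariant dense open set. A general fiber $\Gamma\cong\PP^1$ of the quotient map has just one point outside that open set. So $\Gamma$ meets at most one exceptional divisor, and does so once and transversally. The discrepancy of this divisor exceeds $-1$, and $K_{\hat Q}\cdot\Gamma=-2$. It follows that
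\[
4H\cdot\Gamma=-\nu^*K_Q\cdot\Gamma>1 .
\]
But \eqref{eq:degrees} gives $a\,H\cdot\Gamma\le HM^2\le1$. Hence $a\le3$.

We may assume that $\hat Q$ maps to the minimal resolution $\hat\Sigma$ of $\Sigma$. If $\Sigma$ is a quadric, a cubic cone or a projection of the cubic scroll, then on $\hat\Sigma$ the hyperplane class is numerically the sum of two mobile curves, namely rulings, and an effective divisor. By \eqref{eq:degrees}, one of the two pulls back to a mobile divisor $W$ on $Q$ with $H^2\cdot W\le\frac12$.

Every other irreducible cubic surface has at worst Du Val singularities. Then $\hat\Sigma$ is a sixfold blowup of $\PP^2$, with hyperplane class $3\ell-\sum e_i$ in the usual notation. Twice this class is the sum of
\[
\ell-e_1,\qquad 2\ell-e_2-\cdots-e_5,\qquad 3\ell-e_1-\cdots-e_5-2e_6 .
\]
By Riemann--Roch, each of these has at least two independent sections. So the mobile part of one of their pullbacks has $H^2\cdot W\le\frac23$.
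\end{proof}

\subsection*{The stable limit}
A \emph{Wahl singularity} is a cyclic quotient singularity of type $\frac1{r^2}(1,rs-1)$, with $r\ge2$ and $s$ prime to $r$. It is not Gorenstein. By the classification in \cite[\S3]{ksb}, a quotient surface singularity with a $\QQ$-Gorenstein smoothing either is a Wahl singularity or has a vanishing cycle of self-intersection $-2$ in that smoothing.

\begin{theorem}\label{thm:surfaces}
Let $(X_t)$ be a degeneration of smooth surfaces of degree $d\ge5$ in $\PP^3$, with $d$-fold cyclic covers $Y_t$. Suppose that $H^2(X_t;\QQ)$ and $V(Y_t)$ are inert. Then either the degeneration has good reduction, or its stable limit is a singular normal surface all of whose singularities are Wahl singularities.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:limit} and adjunction, $X$ and its local covers $\tilde X$ are normal surfaces with quotient singularities. Where the Cartier divisor $\tilde X$ is smooth, so is $\tilde Q$. Lemma \ref{lemma:free} then shows that $X$ contains only finitely many singular points of $Q$. So $\Xcal$ is locally the quotient of a Gorenstein family by a cyclic group acting freely off a point. It is therefore a $\QQ$-Gorenstein smoothing of $X$. Since $K_X=(d-4)H|X$ is ample, $X$ is the stable limit.

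Suppose that $X$ has a singularity which is not of Wahl type. Then $X_t$ has a vanishing class of degree $0$ and self-intersection $-2$. As the singularity is rational, this class is of type $(1,1)$ in the limit. By hypothesis it is then of type $(1,1)$ on $X_t$, which contradicts Lemma \ref{lemma:classes}.

It remains to prove good reduction when $X$ is smooth. In that case each local cover $\tilde X\to X$, being normal and unramified off a point, is trivial. Hence $X\subset Q_\reg$. If $\phi$ is an open embedding on $Q_\reg$, then it embeds $X$ in $\PP^3$. Lifts of the $x_i$ to $\mathcal A$ then embed $\Xcal$ in $\PP^3\times B$, and we are done.

Otherwise, let $W$ and $W'$ be general members of the family given by Lemma \ref{lemma:mobile}, and put $L:=\Ocal_X(W)$. Then
\[
0<L\cdot H=d\,H^2\cdot W\le\lfloor 2d/3\rfloor\le d-2 .
\]
Moreover $L^2=X\cdot(W\cap W')\ge0$, because $X$ is ample. The class of $L$ remains of type $(1,1)$ on $X_t$, and this again contradicts Lemma \ref{lemma:classes}.
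\end{proof}

\section{The image of the period map}

Let $\mathcal M$ be the coarse moduli space of smooth hypersurfaces of degree $d>n+2$ and dimension $n\le2$. It is an affine variety. Let $\Psi$ be the period map that assigns to $X$ the polarized integral Hodge structure on the primitive cohomology of $Y$ with its $\mu_d$-action. When $n=2$ we include the primitive cohomology of $X$ as well.

The derivative of $\omega$ in the direction of a form $g$ of degree $d$ is $-cg\Omega/f^{c+1}$. By Griffiths' theory \cite{griffiths}, it is of type $(m,0)$ only if $g$ lies in the Jacobian ideal of $f$. So $\Psi$ has discrete fibers.

Let $Z\subset\mathcal M$ be a closed irreducible subvariety, with normalization $Z^\circ$. By \cite[Theorem 1.1]{bbt}, the closure of $\Psi(Z)$ is a quasi-projective variety and $\Psi|Z$ is algebraic. Let $Z^*$ be the normalization of that closure in the function field of $Z$. Zariski's main theorem identifies $Z^\circ$ with an open subset of $Z^*$. By a \emph{Hodge divisor} of $Z^*$ we mean an irreducible divisor along which the Mumford--Tate group is smaller than the generic one of $Z$.

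\begin{theorem}\label{thm:image}
For plane curves of degree $d\ge4$ and every such $Z$, the set $Z^*-Z^\circ$ is a finite union of Hodge divisors. In particular, every point in the closure of $\Psi(Z)$ that is Hodge generic for $Z$ is the period of a smooth plane curve in $Z$.

For surfaces of degree $d\ge5$ in $\PP^3$, the set $Z^*-Z^\circ$ is a finite union of divisors. Each of these is a Hodge divisor, unless its very general point is the limit period of a degeneration whose stable limit is singular with only Wahl singularities.
\end{theorem}
\begin{proof}
The complement of a dense affine open subset of a variety has pure codimension one. Let $p\in Z^*-Z^\circ$, and choose a curve through $p$ that meets $Z^\circ$. A finite cover of this curve carries a degeneration. It does not have good reduction, since $Z$ is closed in $\mathcal M$ and $Z^\circ\to Z$ is finite. Its period map extends over $0$. So its monodromy is finite, and its limit Hodge structure is the one at $p$.

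If $p$ is Hodge generic for $Z$, then every Hodge tensor at $p$ is a Hodge tensor in the nearby fibers. This applies to the orthogonal projections onto Hodge substructures, and so the variations are inert. Now apply Theorem \ref{thm:curves} or Theorem \ref{thm:surfaces}. Finally, the points that are not Hodge generic form a countable union of proper closed analytic subsets. So an irreducible divisor either is a Hodge divisor or has a Hodge generic very general point.
\end{proof}

\begin{remark}
For plane quartics and $Z=\mathcal M$, the variety $Z^*$ is Kond\=o's ball quotient, and the divisors of the theorem are the nodal and the hyperelliptic one. In higher degree the theorem describes the image only relative to its closure. It does not assert that every component of the Hodge loci involved is missed, nor that $\Psi$ is injective.
\end{remark}

\end{document}
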